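\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\numberwithin{equation}{section}

\renewcommand{\bar}[1]{\overline{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\gp}[3]{\langle #1,#2\rangle_{#3}}
\DeclareMathOperator{\diam}{diam}

\title{Flip Croke-Kleiner admissible groups: Property (QT) without omnipotence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Nguyen and Yang that groups with a flip Croke-Kleiner admissible action have property (QT), and we remove their omnipotence hypothesis. The quasi-trees are obtained directly from a hyperbolic space, by joining two points whenever a geodesic between them avoids a prescribed family of long segments. Neither projection complexes nor residual finiteness are used. The same construction shows that every hyperbolic group has property (QT).
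\end{abstract}
\maketitle

\section{Introduction}

The \emph{admissible groups} of Croke and Kleiner \cite{CK02} split as graphs of groups in the same way as graph manifold groups do. The edge groups are $\Z^2$, and each vertex group is a central extension
\[
1\to \Z\to G_v\to H_v\to 1
\]
of a hyperbolic group $H_v$. A geometric action of an admissible group on a Hadamard space is called a \emph{CKA action}. It is \emph{flip} if the centers of adjacent vertex groups translate in orthogonal directions, as they do in the flip graph manifolds of Kapovich and Leeb \cite{KL98}.

\subsection{Proper actions on finite products of quasi-trees}
By a \emph{quasi-tree} we mean a connected graph, not necessarily locally finite, which is quasi-isometric to a tree. A finitely generated group has \emph{property (QT)} if it has an isometric action on a finite product of quasi-trees whose orbit maps are quasi-isometric embeddings. Bestvina, Bromberg and Fujiwara \cite{BBF2} introduced this property and proved it for mapping class groups and for residually finite hyperbolic groups. Our purpose is to give an elementary proof of the following.

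\begin{thm}\label{thm:main}
If $G\curvearrowright X$ is a flip CKA action, then $G$ has property (QT). In particular, the resulting action on a finite product of quasi-trees is proper.
\end{thm}

Nguyen and Yang \cite[Theorem 1.1]{NY} proved this under the additional hypothesis that every $H_v$ is omnipotent in the sense of Wise. Han, Nguyen and Yang \cite{HNY} then removed the flip condition, keeping omnipotence. Tao \cite{Tao} proved property (QT) for all residually finite admissible groups, using the hierarchically hyperbolic structure found in \cite{HRSS}.

These three proofs follow the plan of \cite{BBF2}. One extends short geodesic segments to quasi-axes and proves distance formulas in terms of projections to the quasi-axes. One then uses separability to find a finite index subgroup whose orbits of quasi-axes satisfy the projection axioms, and applies the projection complex machinery of \cite{BBF}. The proof below needs none of these steps.

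\begin{rem}
Theorem~\ref{thm:main} contains \cite[Theorems 1.1 and 1.5]{NY}. It does not contain the results of \cite{HNY} and \cite{Tao}, since we do not treat actions that are not flip.
\end{rem}

\subsection{Quasi-trees from forbidden segments}
Let $\W$ be a family of geodesic segments of a fixed length in a hyperbolic space $\X$. Form a graph $Q(\W)$ by joining two points of $\X$ when a geodesic between them contains no member of $\W$. Suppose that the first half of a member of $\W$ coarsely determines its terminal point, up to a bounded number of choices. We show in Proposition~\ref{prop:quasitree} that $Q(\W)$ is then a quasi-tree, provided the segments are long enough. This is the new ingredient of the paper. It places no bound on the overlaps between members of $\W$, and for this reason no separability is required. A first application is the following.

\begin{thm}\label{thm:hyp}
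Every hyperbolic group has property (QT).
\end{thm}

Previously this was proved for residually finite groups \cite{BBF2}. Petyt, Spriano and Zalloum \cite{PSZ} ask whether a strong form of (QT) holds without residual finiteness, and a hyperbolic group that is not residually finite is announced in \cite{OAI}.

To prove Theorem~\ref{thm:main}, we first bound distances in $X$ by distances in two hyperbolic spaces $\X_1$ and $\X_2$, each assembled from the base spaces of half of the vertex groups. We then cut a geodesic of $\X_i$ into segments. Apart from a number of leftover segments controlled by the Bass-Serre tree, each one is detected by one of finitely many quasi-trees $Q(\W)$.

Several ideas are borrowed. The spaces $\X_i$ are due to Hume and Sisto \cite{HS13} for flip graph manifolds and to Nguyen and Yang \cite{NY} in general, and the proof of Lemma~\ref{lem:product} is that of \cite{HS13}. Measuring a geodesic by finitely many orbits of its subsegments comes from \cite{BBF2}, and is related to the counting functions of Epstein and Fujiwara \cite{EF}. Our separate treatment of segments near boundary lines parallels the thick distances of \cite{BBF2, NY}. As in \cite{BBF}, quasi-trees are recognized by Manning's criterion. The induction in Lemma~\ref{lem:key} is close in spirit to the use of covers at widely separated scales in \cite{BDS}. All results of these papers that we need are reproved here. Besides Manning's criterion, we quote only standard facts on hyperbolic and CAT(0) spaces and the description of vertex spaces in \cite{CK02}.

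The argument leaves the following open.

\begin{ques}
Does every admissible group have property (QT)?
\end{ques}

\subsection*{Overview}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:quasitrees} constructs the quasi-trees and proves Theorem~\ref{thm:hyp}. Section~\ref{sec:two} treats the spaces $\X_1$ and $\X_2$, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\section{Preliminary}\label{sec:prelim}

\subsection{Hyperbolic spaces}
A \emph{segment} is a geodesic $p\colon[0,L]\to\X$ parametrized by arc length. Its endpoints are $p_-=p(0)$ and $p_+=p(L)$, and its reverse is $\bar p$. Two segments $p,q$ of equal length are \emph{$r$--close} if $d(p(t),q(t))\le r$ for all $t$. We write $N_r(\cdot)$ for closed neighborhoods and give products of quasi-trees the $\ell^1$--metric.

The Gromov product is $\gp xyz=\frac12\bigl(d(z,x)+d(z,y)-d(x,y)\bigr)$. By the triangle inequality,
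\begin{equation}\label{eq:mono}
\gp xyz\ge \gp abz\qquad\text{whenever } a\in[z,x] \text{ and } b\in[z,y].
\end{equation}
We call a geodesic space \emph{$\delta$--hyperbolic}, for an integer $\delta\ge1$, if both of the following hold.
\begin{itemize}
\item[(H1)] The initial subsegments of $[z,x]$ and $[z,y]$ of length $\gp xyz$ are $\delta$--close.
\item[(H2)] $\gp xyz\ge\min\{\gp xuz,\gp uyz\}-\delta$ for all $x,y,z,u$.
\end{itemize}
Up to a change of $\delta$, each is equivalent to the slimness of triangles \cite[III.H.1]{BH99}. By bisection, (H2) gives
\begin{equation}\label{eq:chain}
\gp{y_0}{y_m}z\ge\min_{1\le k\le m}\gp{y_{k-1}}{y_k}z-\delta\lceil\log_2 m\rceil .
\end{equation}

\begin{thm}[{Manning \cite[Theorem 4.6]{Man}}]\label{thm:manning}
A geodesic space is quasi-isometric to a tree if there is $\Delta$ such that any two points $x,y$ have a midpoint which lies within $\Delta$ of every path from $x$ to $y$.
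\end{thm}

\subsection{Flip CKA actions}
\begin{defn}\label{defn:admissible}
Let $G$ be the fundamental group of a finite graph of groups with at least one edge, and let $T$ be the Bass-Serre tree. Then $G$ is \emph{admissible} if the stabilizers in $T$ satisfy the following.
\begin{enumerate}
\item For each vertex $v$, the center $Z_v$ of $G_v$ is infinite cyclic, and $H_v=G_v/Z_v$ is non-elementary hyperbolic.
\item For each edge $e=[v,w]$, we have $G_e\cong\Z^2$, and $Z_v$ and $Z_w$ generate a finite index subgroup of $G_e$.
\item Distinct edges with a common vertex have non-commensurable stabilizers.
\end{enumerate}
A \emph{CKA action} is a proper cocompact isometric action of $G$ on a Hadamard space $X$.
\end{defn}

The following structure is described in \cite[\S\S 3.2 and 4.2]{CK02}. The minimal set of $Z_v$ is a convex subspace $Y_v=\bar Y_v\times\R$ of $X$, and $G$ permutes the spaces $Y_v$ respecting these splittings. The group $Z_v$ acts trivially on $\bar Y_v$, and $H_v$ acts on it properly and cocompactly. So the $\bar Y_v$ are proper CAT(0) spaces with a common hyperbolicity constant $\delta_0$.

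For the edges $e=[v,w]$ there is a $G$--equivariant family of flat planes $F_e\subset Y_v\cap Y_w$, on which $G_e$ acts as a lattice of translations. Inside $Y_v$ we have $F_e=\ell_{v,e}\times\R$, where $\ell_{v,e}$ is a geodesic line in $\bar Y_v$, called a \emph{boundary line}.

\begin{defn}[\cite{NY}]
The action is \emph{flip} if, for every edge $e=[v,w]$, the direction of $\ell_{v,e}$ in $F_e$ is that of the $\R$--factor of $Y_w$. In other words, the splittings $F_e=\ell_{v,e}\times\R$ and $F_e=\ell_{w,e}\times\R$ coincide, with the factors interchanged.
\end{defn}

\begin{lem}\label{lem:bdd}
For every $r$ there is $B(r)$ such that $\diam\bigl(\ell_{v,e}\cap N_r(\ell_{v,e'})\bigr)\le B(r)$ for all distinct edges $e,e'$ at a vertex $v$.
\end{lem}
\begin{proof}
The group $H_v$ has finitely many orbits of edges at $v$, and the stabilizer $E_e=G_e/Z_v$ is cocompact on $\ell_{v,e}$. By properness, a compact set meets $\ell_{v,e}$ for only finitely many $e$. Hence there are finitely many $G$--orbits of triples $(v,e,e')$ with $d(\ell_{v,e},\ell_{v,e'})\le r$, and it suffices to consider one triple.

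If $\ell_{v,e}\cap N_r(\ell_{v,e'})$ were unbounded, then $h\ell_{v,e'}$ would meet a fixed compact set for infinitely many $h\in E_e$. Infinitely many of these $h$ would send $e'$ to the same edge, so $E_e\cap E_{e'}$ would be infinite. Then $G_e\cap G_{e'}$ would have rank two, contrary to Definition~\ref{defn:admissible}(3).
\end{proof}

\section{Quasi-trees from forbidden segments}\label{sec:quasitrees}

In this section $\X$ is any $\delta$--hyperbolic geodesic space.

\begin{defn}
Let $\W$ be a family of segments of equal length which is closed under reversal.
\begin{enumerate}
\item The graph $Q(\W)$ has the points of $\X$ as vertices. Distinct points are adjacent if some geodesic between them has no subsegment in $\W$.
\item $\W$ is \emph{$N$--rigid} if for every $p\in\W$ the set
\[
\{\,q_+ \mid q\in\W,\ \text{the first halves of $p$ and $q$ are $2\delta$--close}\,\}
\]
is covered by $N$ sets of diameter at most $N$.
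\item A segment is \emph{deep} in $\W$ if every segment $2\delta$--close to it belongs to $\W$.
\end{enumerate}
\end{defn}

Every isometry of $\X$ preserving $\W$ induces an automorphism of $Q(\W)$. In the next two subsections, $\W$ is an $N$--rigid family of segments of length $4D$, where $N$ and $D$ are positive integers with
\begin{equation}\label{eq:D}
D\ge N+\delta\lceil\log_2(6ND+8)\rceil .
\end{equation}
For fixed $\delta$ and $N$, this holds for all large $D$. We write $Q=Q(\W)$. Points of $\X$ at distance at most $1$ are equal or adjacent in $Q$, so $Q$ is connected.

\subsection{The bottleneck property}
The next lemma says that a path cannot travel around a point $z$ while staying hidden from $z$ behind members of $\W$.

\begin{lem}\label{lem:key}
Let $z,x_0,\dots,x_n\in\X$ with $d(x_{i-1},x_i)\le1$. Suppose that for each $i$ a geodesic $[z,x_i]$ has a subsegment $p_i\in\W$. Put $a_i=(p_i)_+$ and $t_i=d(z,a_i)$. Then
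\[
\gp{x_0}{x_n}z\ge \min_i t_i-D .
\]
\end{lem}
\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Let $n\ge1$ and $h=\min_i t_i$. Call an index $i$ \emph{low} if $t_i<h+D$, and \emph{high} otherwise.

\emph{Low indices.} Fix an integer $k$ with $0\le k<D$, and consider the indices $i<n$ with $t_i\in[h+k,h+k+1)$. For two such indices $i,j$, the inductive hypothesis gives $\gp{x_i}{x_j}z\ge h-D$. The first halves of $p_i$ and $p_j$ end at distances $t_i-2D$ and $t_j-2D$ from $z$, both less than $h-D$. Since $|t_i-t_j|<1$, these halves are $2\delta$--close by (H1). By rigidity, the indices under consideration fall into at most $N$ \emph{classes}, with $d(a_i,a_j)\le N$ inside each class.

Do this for every $k$, and put $n$ in a class of its own if it is low. The low indices are then divided into at most $ND+1$ classes. For $i,j$ in the same class, \eqref{eq:mono} gives $\gp{x_i}{x_j}z\ge h-N/2$.

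\emph{High indices.} A \emph{block} is a maximal run of consecutive high indices. Some index is low, so the inductive hypothesis applies inside each block. For $i,j$ in the same block it gives $\gp{x_i}{x_j}z\ge(h+D)-D=h$.

\emph{Conclusion.} Say that two indices are \emph{linked} if they are consecutive, or in the same class, or in the same block. For consecutive indices the Gromov product is at least $h-1/2$. So $\gp{x_i}{x_j}z\ge h-N$ for all linked $i,j$.

Take a shortest sequence from $0$ to $n$ in which successive indices are linked. It meets each class at most twice, so it has at most $K=2ND+2$ low terms. Linked high indices lie in the same block, so it never has three high terms in a row. It therefore has at most $K+2(K+1)=6ND+8$ terms. By \eqref{eq:chain} and \eqref{eq:D},
\[
\gp{x_0}{x_n}z\ge h-N-\delta\lceil\log_2(6ND+8)\rceil\ge h-D.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:quasitree}
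The graph $Q$ is a quasi-tree.
\end{prop}
\begin{proof}
Let $z$ lie on a geodesic $[x,y]$ of $\X$. We claim that every edge path of $Q$ from $x$ to $y$ has a vertex within $d_Q$--distance $2$ of $z$.

Replace each edge of the path by a geodesic of $\X$ with no subsegment in $\W$, and subdivide these geodesics. This yields points $x=x_0,\dots,x_n=y$ with $d(x_{i-1},x_i)\le1$, each within $d_Q$--distance $1$ of a vertex of the path. If the claim fails, then $d_Q(z,x_i)\ge2$ for all $i$, so every $[z,x_i]$ has a subsegment in $\W$. As $t_i\ge4D$, Lemma~\ref{lem:key} gives $\gp xyz\ge3D$. But $\gp xyz=0$, and the claim follows.

Now let $\alpha$ be a geodesic of $Q$ from $x$ to $y$, and let $m$ be any point of $\alpha$. Subdivide $[x,y]$ into steps of length at most $1$, by points $x=z_0,\dots,z_l=y$. By the claim there are vertices $x=w_0,\dots,w_l=y$ of $\alpha$ with $d_Q(z_i,w_i)\le2$. Since $d_Q(w_{i-1},w_i)\le5$, some $w_i$ is within $3$ of $m$, and then $d_Q(z_i,m)\le5$. By the claim again, every path from $x$ to $y$ passes within $7$ of $m$. Allowing $x$ and $y$ to lie inside edges raises this constant by at most $2$. So Theorem~\ref{thm:manning} applies.
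\end{proof}

\subsection{A lower bound for distances}

\begin{lem}\label{lem:count}
If a geodesic $\gamma=[x,y]$ of $\X$ has $n$ subsegments with disjoint interiors which are deep in $\W$, then $n\le 2\,d_Q(x,y)$.
\end{lem}
\begin{proof}
Put $f(u)=\gp uyx$, so that $f(x)=0$ and $f(y)=d(x,y)$. Let $p=\gamma|_{[s,s+4D]}$ be deep in $\W$. We first show that two points $u,u'$ with $f(u)\le s-\delta$ and $f(u')\ge s+4D$ are not adjacent in $Q$.

By (H2) we have $f(u)\ge\min\{\gp u{u'}x,f(u')\}-\delta$, which forces $\gp u{u'}x\le s$. Let $\beta$ be a geodesic from $x$ to $u'$ and let $p'=\beta|_{[s,s+4D]}$. By (H1) at $x$, the segments $p$ and $p'$ are $\delta$--close. Every point of $p'$ is within $d(x,u')-\gp u{u'}x=\gp xu{u'}$ of $u'$. So by (H1) at $u'$, any geodesic $[u,u']$ has a subsegment $\delta$--close to $p'$. This subsegment is $2\delta$--close to $p$, so it lies in $\W$, as required.

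Let $x=u_0,\dots,u_k=y$ be a geodesic of $Q$, and let $u_{i+1}$ be its first vertex with $f(u_{i+1})\ge s+4D$. By what we have just shown, $f(u_i)\in(s-\delta,s+4D)$. Thus each of the $n$ subsegments gives an interval containing one of $f(u_0),\dots,f(u_{k-1})$. Since $\delta\le4D$, a number lies in at most two of these intervals. Hence $n\le2k$.
\end{proof}

\subsection{Hyperbolic groups}
The following proof is not needed later, but it is the model for Section~\ref{sec:proof}.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Let $\X$ be a locally finite $\delta$--hyperbolic Cayley graph of a group $H$, and let $M$ bound the number of vertices in a ball of radius $4\delta$. Put $N=\max\{2M,4\delta\}$ and choose $D$ satisfying \eqref{eq:D}. For each of the finitely many geodesic edge paths $p$ of length $4D$ starting at $1$, let $\W_p$ consist of the segments which are $2\delta$--close to a translate of $p$ or $\bar p$.

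Fix $q\in\W_p$. If $q'\in\W_p$ and the first halves of $q$ and $q'$ are $2\delta$--close, then $q'$ is $2\delta$--close to a translate of $p$ or $\bar p$ starting within $4\delta$ of $q_-$. There are at most $2M$ such translates. So $\W_p$ is $N$--rigid, and $H$ acts on the quasi-tree $Q(\W_p)$.

Every geodesic edge path of length $4D$ is deep in some $\W_p$. Lemma~\ref{lem:count} therefore gives
\[
d(1,h)\le 4D\Bigl(1+2\sum_p d_{Q(\W_p)}(1,h)\Bigr)\qquad\text{for all } h\in H.
\]
Orbit maps of finitely generated groups are Lipschitz, so the orbit map to $\prod_pQ(\W_p)$ is a quasi-isometric embedding.
\end{proof}

\section{Two hyperbolic spaces associated to a flip CKA action}\label{sec:two}

From now on, $G\curvearrowright X$ is a flip CKA action. Let $\V_1\sqcup\V_2$ be the bipartition of the vertices of $T$, and let $\dot G$ be the subgroup of index at most $2$ preserving each part.

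\subsection{Construction}
For $i=1,2$, let $P^i_v$ be $\bar Y_v$ if $v\in\V_i$, and the $\R$--factor of $Y_v$ otherwise. Thus $Y_v=P^1_v\times P^2_v$ for every $v$.

Let $e=[v,w]$ with $v\in\V_i$. By the flip condition, the projections of $F_e$ to $\ell_{v,e}\subset P^i_v$ and to $P^i_w$ have the same fibers, and induce an isometry $\ell_{v,e}\to P^i_w$. Let $\X_i$ be obtained by gluing the \emph{pieces} $P^i_v$ along all these isometries, and let $\ell^i_e\subset\X_i$ be the line along which the gluing for $e$ is made. Then $F_e=\ell^1_e\times\ell^2_e$, and a point of $F_e$ has the same coordinates in $\X_1\times\X_2$ whether it is regarded as a point of $Y_v$ or of $Y_w$.

Gluing two CAT(0) spaces along a complete convex subspace gives a CAT(0) space in which both are convex \cite[II.11.1]{BH99}. So the union of the pieces over a finite subtree of $T$ is CAT(0), and is convex in every larger such union. Hence $\X_i$ is a CAT(0) space, possibly incomplete, with convex pieces. The group $\dot G$ acts on it by isometries, and any element of $G-\dot G$ interchanges $\X_1$ and $\X_2$ isometrically. Geodesics have the following form.

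\begin{itemize}
\item[(G)] Let $v_0,\dots,v_n$ be a geodesic of $T$ with edges $e_1,\dots,e_n$, and let $x_0\in P^i_{v_0}$ and $x_{n+1}\in P^i_{v_n}$. Then $[x_0,x_{n+1}]$ is a concatenation of possibly degenerate segments $[x_j,x_{j+1}]\subset P^i_{v_j}$, with $x_j\in\ell^i_{e_j}$ for $1\le j\le n$.
\end{itemize}

By a \emph{line} of $\X_i$ we shall always mean a piece $P^i_w$ with $w\notin\V_i$. Lemma~\ref{lem:bdd} extends to any two distinct lines $\ell=P^i_w$ and $\ell'=P^i_{w'}$:
\begin{equation}\label{eq:bdd}
\diam\bigl(\ell\cap N_r(\ell')\bigr)\le B(r).
\end{equation}
Indeed, let $w,v,w''$ be the first three vertices of $[w,w']$. By (G), every geodesic from $\ell$ to $\ell'$ meets $P^i_{w''}$, and $\ell$ and $P^i_{w''}$ are distinct boundary lines of $\bar Y_v$.

\subsection{Comparison with $X$ and hyperbolicity}

\begin{lem}\label{lem:product}
If $x=(x^1,x^2)\in Y_u$ and $y=(y^1,y^2)\in Y_v$, then
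\[
d_X(x,y)\le d_{\X_1}(x^1,y^1)+d_{\X_2}(x^2,y^2).
\]
\end{lem}
\begin{proof}
Apply (G) along $[u,v]$ to $[x^1,y^1]$ and to $[x^2,y^2]$, obtaining points $x^1_j$ and $x^2_j$. The pair $(x^1_j,x^2_j)$ defines a point $x_j$ of $X$, where $x_0=x$, $x_{n+1}=y$ and $x_j\in F_{e_j}$ otherwise. Both $x_j$ and $x_{j+1}$ lie in the product $Y_{v_j}$, so
\[
d_X(x_j,x_{j+1})\le d_{\X_1}(x^1_j,x^1_{j+1})+d_{\X_2}(x^2_j,x^2_{j+1}).
\]
Now sum over $j$.
\end{proof}

\begin{lem}\label{lem:hyperbolic}
The spaces $\X_1$ and $\X_2$ are hyperbolic.
\end{lem}
\begin{proof}
Fix $i$ and omit the superscript. A \emph{$K$--center} of a triangle is a point within $K$ of all three sides. By convexity of the metric, a triangle with a $K$--center is $2K$--slim. So it suffices to find $K$--centers for a uniform $K$.

Put $C=2\delta_0+B(2\delta_0)$. A \emph{move} replaces a vertex $x$ of a triangle $xyz$ by a point $x'$ within $C$ of both $[x,y]$ and $[x,z]$. By convexity, $[x',y]\subset N_C([x,y])$ and $[x',z]\subset N_C([x,z])$. So a $K$--center of $x'yz$ is a $(K+C)$--center of $xyz$.

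Let $x\in P_{u_1}$, $y\in P_{u_2}$ and $z\in P_{u_3}$, and let $m$ be the median of $u_1,u_2,u_3$ in $T$. We show that at most two moves bring $x$ into $P_m$. Suppose $x\notin P_m$. Then $[u_1,m]$ contains a vertex of $\V_i$ other than $m$. Let $v$ be the last one, and let $\ell$ be the line of the edge leaving $v$ towards $m$. Note that $\ell\subset P_m$.

If $v\ne u_1$, let $\ell'$ be the line of the edge leaving $v$ towards $u_1$. By (G), the sides $[x,y]$ and $[x,z]$ contain segments $[a',a]$ and $[b',b]$ of $\bar Y_v$, with $a',b'\in\ell'$ and $a,b\in\ell$. Every point of $[a',b']$ is within $2\delta_0$ of $[a',a]$, of $[b',b]$ or of $[a,b]$. The points of the last kind form a set of diameter at most $B(2\delta_0)$. Hence the last point of $[a',b']$ within $2\delta_0$ of $[a',a]$ is within $C$ of $[b',b]$. So after one move we may assume that $x\in\bar Y_v$.

Now $[x,y]$ and $[x,z]$ meet $\ell$ in points $a$ and $b$. The triangle $xab$ lies in $\bar Y_v$, so some point of $[a,b]\subset\ell$ is within $\delta_0$ of both other sides. A second move takes $x$ to this point of $P_m$.

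Replacing $u_1$ by $m$ does not change the median, so we can treat $y$ and $z$ in the same way. The final triangle lies in $P_m$ and has a $\delta_0$--center. Hence $xyz$ has a $(6C+\delta_0)$--center.
\end{proof}

\section{Proper action on a finite product of quasi-trees}\label{sec:proof}

\subsection{Quasi-trees for $\X_1$ and $\X_2$}

\begin{prop}\label{prop:families}
Let $\X\in\{\X_1,\X_2\}$. There are a constant $D$ and finitely many $\dot G$--invariant families $\W_0,\dots,\W_k$ of segments in $\X$ such that each $Q_j=Q(\W_j)$ is a quasi-tree and
\begin{equation}\label{eq:main}
d_\X(x,y)\le 8D\Bigl(1+d_T(u,v)+2\sum_{j=0}^k d_{Q_j}(x,y)\Bigr)
\end{equation}
whenever $x$ lies in the piece $P_u$ and $y$ lies in the piece $P_v$.
\end{prop}
\begin{proof}
\textbf{Step 1: The constants and the families.}
Let $\X$ be $\delta$--hyperbolic. Since the actions $H_v\curvearrowright\bar Y_v$ are proper and cocompact, there is an integer $M$ with
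\[
\#\{h\in H_v\mid d(ha,b)\le8\delta\}\le M\qquad\text{for all $v$ and all } a,b\in\bar Y_v .
\]
Put $N=\max\{2M,70\delta\}$. Choose an integer $D$ so large that $2D>22\delta+B(24\delta)$ and that both $D$ and $2D$ satisfy \eqref{eq:D}.

Every piece is contained in a piece of the form $\bar Y_v$. By cocompactness and convexity of the metric, there is a finite set of segments of length $8D$, each lying in a piece $\bar Y_v$, such that every segment of length $8D$ in a piece is $\delta$--close to a $\dot G$--translate of one of them. Call a member of this set \emph{peripheral} if one of its two halves lies in the $8\delta$--neighborhood of a line. Let $p_1,\dots,p_k$ be the members which are not peripheral. We define the following families.
\begin{itemize}
\item $\W_0$ consists of the segments of length $4D$ which lie in the $11\delta$--neighborhood of some line.
\item For $j\ge1$, $\W_j$ consists of the segments which are $3\delta$--close to a $\dot G$--translate of $p_j$ or $\bar p_j$.
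\end{itemize}
They are $\dot G$--invariant and closed under reversal. By Proposition~\ref{prop:quasitree}, applied with $D$ for $\W_0$ and with $2D$ for the others, the $Q_j$ are quasi-trees once we check that the families are $N$--rigid. So fix $q\in\W_j$, and let $q'\in\W_j$ be such that the first halves of $q$ and $q'$ are $2\delta$--close.

\textbf{Step 2: Rigidity of $\W_0$.}
Let $q\subset N_{11\delta}(\ell)$ and $q'\subset N_{11\delta}(\ell')$ for lines $\ell,\ell'$. Let $c$ and $c_1$ be the points of $\ell$ nearest to $q(0)$ and $q(2D)$. Both lie in $N_{24\delta}(\ell')$, and $d(c,c_1)\ge2D-22\delta>B(24\delta)$. So $\ell'=\ell$ by \eqref{eq:bdd}.

Let $c'$ be the point of $\ell$ nearest to $q'_+$. Since $d(c,q'_-)\le13\delta$, we have $|d(c,c')-4D|\le24\delta$. Hence $q'_+$ is within $35\delta$ of one of the two points of $\ell$ at distance $4D$ from $c$. Thus $\W_0$ is $N$--rigid.

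\textbf{Step 3: Rigidity of $\W_j$ for $j\ge1$.}
Write $p=p_j\subset\bar Y_v$. After translating, we may assume that $q$ is $3\delta$--close to $p^*$, where $p^*$ is $p$ or $\bar p$. The segment $q'$ is $3\delta$--close to some $p'\in\{gp,g\bar p\}$ with $g\in\dot G$. Then the first halves of $p^*$ and $p'$ are $8\delta$--close.

Suppose that $gv\ne v$, and let $\ell$ be the line of the first edge of $[v,gv]$. By (G), every geodesic from $\bar Y_v$ to $\bar Y_{gv}$ meets $\ell$. So the first half of $p^*$ lies in $N_{8\delta}(\ell)$, which is impossible as $p$ is not peripheral.

Thus $g\in G_v$, and $g$ acts on $\bar Y_v$ through $H_v$. As $p'$ starts within $8\delta$ of $p^*_-$, there are at most $2M$ possibilities for $p'$. Finally $d(q'_+,p'_+)\le3\delta$, so $\W_j$ is $N$--rigid.

\textbf{Step 4: The inequality.}
By (G), the geodesic $[x,y]$ is a concatenation of $d_T(u,v)+1$ segments, each lying in a piece. So it contains at least
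\[
\frac{d_\X(x,y)}{8D}-d_T(u,v)-1
\]
subsegments of length $8D$ which have disjoint interiors and each lie in a piece. Let $\sigma$ be one of them. If $\sigma$ is $\delta$--close to a translate of some $p_j$, then it is deep in $\W_j$. Otherwise it is $\delta$--close to a translate of a peripheral segment. In that case one of its halves lies in the $9\delta$--neighborhood of a line, and this half is deep in $\W_0$. By Lemma~\ref{lem:count}, the number of subsegments $\sigma$ is at most $2\sum_jd_{Q_j}(x,y)$. This is \eqref{eq:main}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:families} to $\X_1$ and $\X_2$, and let $D$ be the larger of the two constants. If $\dot G\ne G$, take as the families in $\X_2$ the images of those in $\X_1$ under an element of $G-\dot G$. In either case $G$ permutes the families. So it acts by isometries, possibly permuting the factors, on the finite product of quasi-trees
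\[
\mathcal Q=T\times\prod_\W Q(\W),
\]
where $\W$ runs over the families in both spaces.

Fix a vertex $v$ and a point $o=(o^1,o^2)\in Y_v$. Let $\xi\in\mathcal Q$ have coordinate $v$ in $T$, and coordinate $o^i$ in each factor coming from $\X_i$. For $g\in G$, the point $g\xi$ is obtained in the same way from $gv$ and $go\in Y_{gv}$. Lemma~\ref{lem:product} and \eqref{eq:main} give
\[
d_X(o,go)\le16D\bigl(1+d_{\mathcal Q}(\xi,g\xi)\bigr).
\]
By the \v{S}varc--Milnor lemma, $d_X(o,go)$ is comparable to the word length of $g$. The orbit map $g\mapsto g\xi$ is also Lipschitz, so it is a quasi-isometric embedding. In particular, the action of $G$ on $\mathcal Q$ is proper.
\end{proof}

\end{document}
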